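\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\scu}{\mathrm{sc}}
\newcommand{\back}{\backslash}

\title{On the socle of the tautological ring of lattice polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

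\begin{document}
\maketitle

\section{Introduction}

This paper is concerned with the top degrees of the tautological ring $R^\bullet(\FF_\Lambda)$ of the moduli space of K3 surfaces polarized by a lattice $\Lambda$. Put $d=\dim\FF_\Lambda=20-\operatorname{rank}\Lambda$. By analogy with Faber's conjectures for the moduli of curves, Oprea and Pandharipande conjectured in 2015 that, for every $\Lambda$ with $d>3$,
\begin{equation}\label{OP}
R^{d-2}(\FF_\Lambda)\simeq\Q,\qquad R^{d-1}(\FF_\Lambda)=R^d(\FF_\Lambda)=0;
\end{equation}
see \cite[Conjecture 2]{COP}. We obtain two results.

First, the conjecture is false. For each $d$ with $4\le d\le 8$, the dimension of $R^{d-2}(\FF_\Lambda)$ is unbounded as $\Lambda$ varies. For $d=4,5$, so is the dimension of $R^{d-1}(\FF_\Lambda)$. The extra classes are already nonzero in cohomology. They come from special cycles whose weight function is supercuspidal at one prime.

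Second, in cohomology there are no other exceptional dimensions. If $d\ge 9$, the image of the tautological ring in cohomology satisfies \eqref{OP} for every $\Lambda$. Here the main step is to show that a primitive class of degree $2$ or $4$ is determined by its restriction to the boundary. The Siegel--Weil formula reduces this to the nonvanishing of a pullback of an Eisenstein series.

The conjecture was proved for elliptic K3 surfaces, where $d=18$, by Canning and Kong \cite{CK}, and for K3 surfaces of degree $2$ by Canning, Oprea and Pandharipande \cite{COP}. The powers of the Hodge class were studied by van der Geer and Katsura \cite{GK}. Petersen \cite{Pet} treated the vanishing part of \eqref{OP} in cohomology; his statement needs a correction for $d=4,5$, see Remark~\ref{rem-pet}. For $d=19$, the question of the socle in cohomology is raised in \cite[Remark 2.5]{Pet} and in the introduction of \cite{PY}.

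The work closest to our second result concerns divisors. Using the local obstructions of Bruinier and Freitag \cite{BF}, Huang, Li, M\"uller and Ye \cite{HLMY} showed that certain Baily--Borel compactifications have Picard number one. Li and Ye \cite{LY} extended this to all levels for $d\ge10$. The socle is governed by classes of codimension two, and to reach $d=9$ we use the cusps of both dimensions.

We now fix notation and state the results precisely.

\subsection{Background}
Let $\Lambda$ be a primitive sublattice of signature $(1,19-d)$ in the K3 lattice. Put $L=\Lambda^\perp(-1)$ and $V=L\otimes\Q$, so that $V$ has signature $(d,2)$. For $x\in V^c$ write $Q(x)=\frac12((x_i,x_j))$. Let $D$ be the space of oriented negative planes in $V_\R$. As in \cite[\S1.3]{PY},
$$\FF_\Lambda=\widetilde{\Or}(L)\back D,\qquad \widetilde{\Or}(L)=\ker\big(\Or(L)\to\Or(L^\vee/L)\big).$$
This space is connected, or has two components exchanged by complex conjugation.

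Let $\Gamma\subset\Or(V)$ be a congruence subgroup and let $x\in V^c$ with $Q(x)>0$. The planes orthogonal to $x$ form a subdomain $D_x$, and we have a special cycle of codimension $c$,
$$Z(x)=\Gamma_x\back D_x\longrightarrow\Gamma\back D.$$
For $\Gamma=\widetilde\Or(L)$ these are the Noether--Lefschetz loci. By the theorem of Pandharipande and Yin \cite{PY}, we may take $R^\bullet(\FF_\Lambda)$ to be the subring of the rational Chow ring that they generate. It contains the class $\lambda$ of the Hodge line bundle $\LL$ \cite[Theorem 1.2]{BKPS}. We write $RH^c(\FF_\Lambda)$ for the image of $R^c(\FF_\Lambda)$ in $H^{2c}(\FF_\Lambda,\Q)$.

For $T>0$, a Schwartz function $\phi\in S(V(\A_f)^c)$, and a neat $\Gamma$ fixing $\phi$, the weighted cycle class is
$$Z(T,\phi)=\sum_{x\in\Gamma\back V^c,\ Q(x)=T}\phi(x)\,[Z(x)]\ \in H^{2c}(\Gamma\back D).$$
It is compatible with pullback to subgroups \cite{Ku97}. Cohomology has complex coefficients unless otherwise indicated. We write $H^i_!$ for the image of $H^i_c\to H^i$, and call its elements \emph{interior}.

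The class $\lambda$ is ample on the Baily--Borel compactification, whose boundary has dimension at most $1$. Two general hyperplane sections, for a power of $\LL$, therefore meet in a compact subvariety of $\Gamma\back D$. Hence, for $d\ge 3$,
\begin{equation}\label{lambda}
\lambda^{d-2}\ne0\qquad\text{and}\qquad \lambda^2\in H^4_!(\Gamma\back D).
\end{equation}

\subsection{Results}
Let $M$ be an even lattice of signature $(d,2)$ with $d\le8$. For every $N\ge1$, the lattice $M(-N)$ embeds primitively in the K3 lattice \cite[Theorem 1.12.4]{Nik}. Let $\Lambda_N$ be its orthogonal complement.

\begin{theoa}
Suppose that $4\le d\le 8$, and let $B>0$. For every $M$ and all sufficiently divisible $N$,
$$\dim RH^{d-2}(\FF_{\Lambda_N})>B.$$
If $d=4$ or $5$, then also $\dim RH^{d-1}(\FF_{\Lambda_N})>B$ for all sufficiently divisible $N$.
\end{theoa}

\noindent{\bf Example.} Take $M=E_8\oplus A_2(-2)$ and $N=6$. Then $\Lambda=\Lambda_6$ has rank $12$, and
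\begin{equation}\label{example}
\Lambda^\perp\simeq E_8(-6)\oplus A_2(12),\qquad \dim RH^6(\FF_\Lambda)\ge29,
\end{equation}
where \eqref{OP} predicts dimension $1$. Besides $\lambda^6$, we find a copy of the exterior square of the reflection representation of the Weyl group of $E_8$.

For the second result, recall that the lowest weight part $W_iH^i$ of the cohomology contains the classes of all algebraic cycles.

\begin{theob}
Let $V$ be any rational quadratic space of signature $(d,2)$, let $\Gamma\subset\Or(V)$ be a congruence subgroup, and let $X$ be a connected component of $\Gamma\back D$.

{\rm (i)} If $d\ge9$, then $W_{2d-4}H^{2d-4}(X,\Q)=\Q\,\lambda^{d-2}$.

{\rm (ii)} If $d\ge6$, then $W_{2d-2}H^{2d-2}(X,\Q)=0$.
\end{theob}

Complex conjugation preserves each Noether--Lefschetz locus, so a class in $RH^c(\FF_\Lambda)$ is determined by its restriction to one component. Also $H^{2d}(\FF_\Lambda)=0$, by noncompactness. The two theorems therefore give the following.

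\begin{cor}
Fix $d$ with $4\le d\le19$. The space $RH^{d-2}(\FF_\Lambda)$ is one dimensional for all $\Lambda$ of rank $20-d$ if and only if $d\ge9$. The spaces $RH^{d-1}(\FF_\Lambda)$ and $RH^d(\FF_\Lambda)$ vanish for all such $\Lambda$ if and only if $d\ge6$.
\end{cor}

\begin{rem}\label{rem-pet}
(i) Part (ii) of Theorem B is stated for $\FF_\Lambda$, in the range $d\ge4$, in \cite[Theorem 2.2]{Pet}. The argument there uses the vanishing of $\lambda^{e-1}$ on every Noether--Lefschetz locus of dimension $e\ge3$. For $e=3,4$, however, the quadratic space of such a locus can have Witt index $1$. Its boundary is then finite, a general hyperplane section is compact, and $\lambda^{e-1}\ne0$. Theorems A and B show that the correct range is $d\ge6$. In particular, the application to $d=19$ in \cite{Pet} stands.

(ii) Theorem A disproves \eqref{OP} in the Chow ring. Theorem B concerns cohomology only, and does not decide \eqref{OP} in the Chow ring for $d\ge9$.

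(iii) Theorem B uses \cite{BLMM}, and hence Arthur's classification; for the weighted fundamental lemma underlying the latter, see \cite{HD}. Theorem A uses neither.
\end{rem}

\subsection{Outline of contents}
In Section~\ref{sec2} we prove Theorem A, granting the existence of supercuspidal weight functions. In Section~\ref{sec3} we use the Siegel--Weil formula to show that primitive harmonic forms of small degree have nonzero constant terms. In Section~\ref{sec4} we pass from constant terms to boundary cohomology and prove Theorem B. Section~\ref{sec5} is local. It constructs the weight functions, including those needed for \eqref{example}.

\section{Supercuspidal special cycles}\label{sec2}

Fix $M$, and put $V=M\otimes\Q$ and $G=\Spin(V)$. For a neat compact open subgroup $K\subset G(\A_f)$, strong approximation gives
$$X_K:=G(\Q)\back D\times G(\A_f)/K=\Gamma_K\back D,\qquad \Gamma_K=G(\Q)\cap K.$$
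Let $X_K^*$ be the Baily--Borel compactification. Write $H^\bullet_c(X)$, $IH^\bullet(X^*)$ and $H^\bullet(X)$ for the direct limits over $K$. They are smooth representations of $G(\A_f)$, and the action commutes with $\lambda$. The map $\phi\mapsto Z(T,\phi)$ is equivariant for $G(\Q)$, hence for $G(\A_f)$ by density.

Fix a prime $p$. For a smooth representation $E$ of $G(\Q_p)$, let $E^{\scu}$ be the largest subrepresentation all of whose proper Jacquet modules vanish. By the Bernstein decomposition \cite{Ber}, it is a functorial direct summand. In particular, $E\mapsto E^{\scu}$ is exact.

\subsection{The Lefschetz property}

\begin{prop}\label{HL}
For $i\le d$, multiplication by $\lambda^{d-i}$ is an isomorphism from $H^i(X)^{\scu}$ to $H^{2d-i}(X)^{\scu}$.
\end{prop}

\begin{proof}
The Borel--Serre boundary $\partial X$ has finitely many strata, indexed by the conjugacy classes of proper rational parabolic subgroups $P$. In the limit over $K$, the compactly supported cohomology of the stratum of $P$ is induced from a representation of $P(\A_f)$. The unipotent radical $N_P(\A_f)$ acts trivially on the inducing representation, since the cohomology of the nilmanifold fibers is that of the Lie algebra of $N_P$; cf.\ \cite{Sch}. By Frobenius reciprocity, the induced representation has no supercuspidal part. By exactness, $H^\bullet(\partial X)^{\scu}=0$.

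It follows that the composite
$$H^\bullet_c(X)^{\scu}\longrightarrow IH^\bullet(X^*)^{\scu}\longrightarrow H^\bullet(X)^{\scu}$$
is an isomorphism. Thus $H^\bullet(X)^{\scu}$ is a direct summand of $IH^\bullet(X^*)$ as a graded $\C[\lambda]$-module. The hard Lefschetz theorem holds for $IH^\bullet(X^*)$ \cite{BBD}, and it passes to direct summands.
\end{proof}

\subsection{Nonvanishing}
We control intersections by an auxiliary congruence condition, in the spirit of Millson and Raghunathan \cite{MR}.

\begin{prop}\label{nonzero}
Suppose that $d\ge2c+2$. Let $\varphi\in S(V_p^c)$ be supported in $M_p^c$, and let $x\in M^c$ satisfy $T=Q(x)>0$ and $\varphi(x)\ne0$. Let $q$ be an integer prime to $p$ with $q^2>4Q(x_i)$ for all $i$. Let $\varphi^p$ be the characteristic function of $x+q\prod_{\ell\ne p}M_\ell^c$. Then
$$Z(T,\varphi\otimes\varphi^p)\ne0\quad\text{in } H^{2c}(X).$$
\end{prop}

\begin{proof}
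Take $K$ neat, fixing $\varphi\otimes\varphi^p$, preserving $M\otimes\widehat\Z$, and acting trivially on $M/qM$. The set
$$\Omega=\{\,y\in x+qM^c\mid Q(y)=T\,\}$$
is stable under $\Gamma_K$, and our class is $\sum_{y\in\Gamma_K\back\Omega}\varphi(y)[Z(y)]$.

Suppose that $y,y'\in\Omega$ and $z\in D_y\cap D_{y'}$. Then $y_i$ and $y_i'$ lie in the positive definite space $z^\perp$, so
$$0\le Q(y_i-y_i')\le4Q(x_i)<q^2.$$
Since $Q(y_i-y'_i)\in q^2\Z$, we get $y=y'$. The $Z(y)$, for $y\in\Gamma_K\back\Omega$, are therefore pairwise disjoint closed submanifolds of $X_K$.

The normal bundle of $Z(x)$ is $(\LL^{-1})^{\oplus c}$. Hence the restriction of our class to $Z(x)$ is $\varphi(x)(-\lambda)^c$. As $\dim Z(x)=d-c\ge c+2$, this is nonzero by \eqref{lambda}, applied to $Z(x)$.
\end{proof}

\subsection{Proof of Theorem A}
Put $c=1$ if $d=4,5$, and $c=2$ if $d=6,7,8$. Then $2c+2\le d\le 3c+2$.

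We first choose $p$ so that $V_p$ has Witt index $2c$. For $d=4$ or $8$ the signed discriminant of $V$ is negative, and we take a prime at which it is not a square. For $d=6$ we take an odd $p\nmid\det M$ at which it is a square. For $d=7$ any odd $p\nmid\det M$ will do. For $d=5$, the space $V$ is the sum of two hyperbolic planes and a positive definite ternary space. The latter is anisotropic at some finite prime, by Hilbert reciprocity, and we take this prime.

By Proposition~\ref{local} below, there is a nonzero $\varphi\in S(V_p^c)^{\scu}$. After a dilation, we may assume that it is supported in $M_p^c$. Choose $x_0\in M^c$ with $\varphi(x_0)\ne0$, and $y\in M^c$ with $Q(y)>0$. For large $j$, the tuple $x=x_0+p^jy$ satisfies the hypotheses of Proposition~\ref{nonzero}. With $\phi=\varphi\otimes\varphi^p$, we obtain a nonzero subrepresentation
$$E=\operatorname{span}\{\,Z(T,g\phi)\mid g\in G(\Q_p)\,\}\ \subset H^{2c}(X)^{\scu}.$$
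It is infinite dimensional, since unipotent radicals act trivially in a finite dimensional smooth representation. By Proposition~\ref{HL}, multiplication by $\lambda^i$ is injective on $E$ for $0\le i\le d-2c$.

Choose more than $B$ linearly independent classes $Z(T,g\phi)$. The elements of $\widetilde\Or(M(N))$ are congruent to $1$ modulo $N$. For sufficiently divisible $N$, this group is therefore neat and fixes the finitely many functions $g\phi$. Our classes are then pullbacks of elements of $RH^c(\FF_{\Lambda_N})\otimes\C$. Multiplying by powers of $\lambda$, we find
$$\dim RH^n(\FF_{\Lambda_N})>B\qquad\text{for } c\le n\le d-c.$$
This range contains $d-2$, and it contains $d-1$ when $c=1$. \qed

\begin{rem}
Suppose that a weight function is supported in $a^{-1}\widehat M^c$ and is invariant under translation by $b\widehat M^c$, where $ab\mid N$. The substitution $x\mapsto ax/N$ expresses its cycle in terms of the Heegner cycles of $M(N)$, which are indexed by a Gram matrix and by classes in the discriminant group. So Theorem A does not depend on separating Noether--Lefschetz loci into components.
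\end{rem}

\section{The Siegel--Weil formula and constant terms}\label{sec3}

Throughout this section and Section~\ref{sec41} we assume that
\begin{equation}\label{range}
r\in\{1,2\},\qquad d\ge3r+3.
\end{equation}
In particular $d>4r$, and $V$ has Witt index $2$. Put $H=\SO(V)$ and
$$S_K=H(\Q)\back D\times H(\A_f)/K,$$
with $K$ neat. The locally constant functions on the $S_K$ are spanned by the characters $\xi=\xi_0\circ\nu$, where $\nu$ is the spinor norm and $\xi_0$ is a Hecke character with $\xi_0^2=1$.

\subsection{Harmonic forms and theta lifts}
The boundary of $S_K^*$ has codimension $d-1>2r$. Together with Zucker's conjecture \cite{Loo,SS}, this identifies $H^{2r}(S_K)$ with $IH^{2r}(S_K^*)$ and with the space of square integrable harmonic forms. Since $2r<d/2$, the classification of Vogan and Zuckerman \cite{VZ} gives an orthogonal decomposition, cf.\ \cite{BLMM},
\begin{equation}\label{decomp}
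\varinjlim_K H^{2r}(S_K)=\bigoplus_{i=0}^r\lambda^{r-i}\,\HH_i.
\end{equation}
Here $\HH_i$ consists of the square integrable harmonic $2i$-forms with values in the $\SO(d)$-type of highest weight $(2^i)=(2,\dots,2,0,\dots,0)$, with $i$ entries equal to $2$. It is a semisimple $H(\A_f)$-module.

Explicitly, choose orthonormal bases $f_1,f_2$ of $z\in D$ and $e_0,\dots,e_{d-1}$ of $z^\perp$. Let $a_i,b_i$ be dual to the basis $e_i\otimes f_1$, $e_i\otimes f_2$ of $T_zD$. The value at $z$ of a form of type $(2^r)$ is
\begin{equation}\label{tensor}
\sum_{|I|=|I'|=r}W_{I,I'}\,a_I\wedge b_{I'},
\end{equation}
where $W\in\operatorname{Sym}^2(\wedge^r\C^d)$ is traceless.

From now on, $\pi$ denotes an irreducible space of cusp forms on $\Mp_{2r}(\A)$ generated by a holomorphic Siegel cusp form of genus $r$ and scalar weight $k=\frac d2+1$. For a quadratic space $U$ in the Witt class of $V$, let $\Theta_U(\pi)$ be the span of the theta lifts
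$$\theta_U(f,\Phi)(h)=\int_{\Sp_{2r}(\Q)\back\Sp_{2r}(\A)}\theta(g,h;\Phi)\,\overline{f(g)}\,dg,\qquad f\in\pi,\ \Phi\in S(U(\A)^r).$$
We write $\theta(\pi_v)$ for the irreducible local lift to $\Or(V_v)$.

\begin{lem}\label{irred}
{\rm (i)} If $\Theta_V(\pi)\ne0$, it is isomorphic to $\bigotimes_v\theta(\pi_v)$ and is irreducible under $H(\A)$.

{\rm (ii)} In that case, the $H(\A_f)$-module $\xi\otimes\theta(\pi_f)$ determines $\xi$ and the isomorphism class of $\pi_f$.
\end{lem}

\begin{proof}
Since $d>2r+1$, the theta kernel is square integrable in $h$, by Weil's criterion. Howe duality \cite{How,GT} then gives the isomorphism in (i), as in \cite[Corollary 7.1.3]{KR94}.

For an irreducible representation $\sigma$ of $\Or(V_v)$, the genera in which $\sigma$ and $\sigma\otimes\det$ first occur add up to $d+2$ \cite{SZ}. As $d+2>2r$, the representation $\theta(\pi_v)\otimes\det$ does not occur in genus $r$. Hence the restriction of $\theta(\pi_v)$ to $\SO(V_v)$ is irreducible, and it determines $\pi_v$.

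It remains to recover $\xi$. At almost every $p$, the Satake parameter of $\theta(\pi_p)$ has, in the standard representation, the $d+1-2r$ positive eigenvalues
$$p^{d/2-r},\ p^{d/2-r-1},\ \dots,\ p^{r-d/2},$$
and at most $2r+1$ others \cite{Ku86}. Since $d>4r$, more than half of the eigenvalues are positive. Twisting by $\xi$ multiplies all of them by $\xi_0(p)$. So $\xi_0(p)$ is determined for almost all $p$.
\end{proof}

For $\phi\in S(V(\A_f)^r)$, let $\vartheta(\tau,\phi)$ be the Kudla--Millson theta form. It is a closed $2r$-form, modular of weight $k$ in $\tau$. By \cite{KM}, its cohomology class is the holomorphic series $\sum_{T\ge0}Z(T,\phi)\,q^T$, in which the terms with singular $T$ are divisible by $\lambda$.

Let $\vartheta(f,\phi)$ be the Petersson product of $\vartheta(\tau,\phi)$ with a holomorphic cusp form $f$. Let $\HH(\pi)$ be the span of these forms for $f$ in $\pi$. Their coefficients lie in $\Theta_V(\pi)$, whose real component is the Vogan--Zuckerman module with lowest type $(2^r)$ \cite{Li90}. Thus $\HH(\pi)\subset\HH_r$.

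\begin{lem}\label{span}
Every irreducible $H(\A_f)$-submodule of $\HH_r$ has the form $\xi\,\HH(\pi)$.
\end{lem}

\begin{proof}
The main theorem of \cite{BLMM} states that, for $r<\min\{(d+1)/3,\,d/2\}$, the space $\HH_r$ is spanned by the projections of the restrictions of the classes $Z(T,\phi)$ to connected components. Equivalently, it is spanned by the projections of the classes $\xi\,Z(T,\phi)$.

Suppose that $\alpha\in\HH_r$ is orthogonal to every $\xi\,\HH(\pi)$. The function $F(\tau)=\langle\vartheta(\tau,\phi),\xi\alpha\rangle$ depends only on the class of the closed square integrable form $\vartheta(\tau,\phi)$. It is therefore a holomorphic modular form with no singular Fourier coefficients. This holds for all $\phi$, so $F$ is a cusp form. Then
$$\langle F,F\rangle=\langle\vartheta(F,\phi),\xi\alpha\rangle=0.$$
Hence $\alpha$ is orthogonal to all $\xi\,Z(T,\phi)$, and $\alpha=0$. By admissibility, the spaces $\xi\,\HH(\pi)$ span $\HH_r$.

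Let $\mathcal M(\pi_f)$ be the multiplicity space of $\pi_f$ in the holomorphic cusp forms of weight $k$. By Lemma~\ref{irred}(i), $\HH_r$ is a quotient of a direct sum of modules
$$\overline{\mathcal M(\pi_f)}\otimes\big(\xi\otimes\theta(\pi_f)\big).$$
By Lemma~\ref{irred}(ii), these are the isotypic components of that sum. An irreducible submodule of $\HH_r$ thus comes from one $\xi$ and one line in one $\mathcal M(\pi_f)$.
\end{proof}

\subsection{Inner products}
Let $J\subset V$ be an isotropic subspace of dimension $j=1$ or $2$, and write $V=J\oplus U\oplus J^*$. The space $U$ has signature $(d-j,2-j)$ and dimension $m=d+2-2j$.

We compute inner products in $\Theta_U(\pi)$ by pulling back a Siegel Eisenstein series. This is the method of Rallis, as used by Li \cite{Li92}; for the corresponding description of intersection numbers of special cycles, see \cite{Ku97,Ku20}. The point of the next statement is that it imposes no local condition on $\pi$.

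\begin{prop}\label{lift}
If $m\ge3r+3$, then $\Theta_U(\pi)\ne0$ for every $\pi$.
\end{prop}

\begin{proof}
Put $s_0=(m-2r-1)/2$. Let $I(s)$ be the degenerate principal series of $\Mp_{4r}$ attached to the discriminant character $\chi$ of $U$, and let $\iota$ be the doubling map from $\Mp_{2r}\times\Mp_{2r}$. Two Schwartz functions $\Phi,\Phi'$ define a Siegel--Weil section $\Psi\in I(s_0)$ with
$$\Psi(\iota(g,1))=\langle\omega(g)\Phi,\Phi'\rangle.$$
At a place $v$, these sections span a submodule $R(U_v)\subset I_v(s_0)$.

The Witt index of $U$ is at most $1$, and $m-1>2r+1$. So the theta integral of genus $2r$ over $\Or(U)$ converges. By the Siegel--Weil formula in the convergent range (\cite{KR88}; see \cite{GQT} for a statement including odd $m$), the Eisenstein series of $\Psi$ is holomorphic at $s_0$, and its value is a nonzero constant times this integral. We integrate its pullback under $\iota$ against $f,f'\in\pi$. For factorizable data, the doubling identity \cite{PSR,Li92} gives
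\begin{equation}\label{RIP}
\langle\theta_U(f,\Phi),\theta_U(f',\Phi')\rangle
=C\,L^\Sigma\big(\tfrac m2-r,\pi\otimes\chi\big)\prod_{v\in\Sigma}Z_v(\Psi_v,f_v,f_v').
\end{equation}
Here $\Sigma$ is a large finite set of places, $L^\Sigma$ is the partial standard $L$-function, and
$$Z_v(\Psi_v,f_v,f'_v)=\int_{\Sp_{2r}(\Q_v)}\Psi_v(\iota(g,1))\,\overline{\langle\pi_v(g)f_v,f_v'\rangle}\,dg.$$
The factor $C$ is nonzero: apart from a constant, it is the inverse of a product of Dirichlet $L$-values at points greater than $1$.

No further continuation of the local integrals is needed. In Cartan coordinates $t_1\ge\dots\ge t_r\ge1$, a section of $I_v(s_0)$ is $O(\prod t_i^{-m/2})$, while the Haar density is $O(\prod t_i^{2(r-i+1)})$. As $m>4r$, the integrals converge absolutely near $s_0$. We now check that the factors of \eqref{RIP} can be made nonzero.

\emph{The $L$-value.} For a holomorphic cusp form of genus $r$ and integral or half-integral weight, the Euler product $L^\Sigma(s,\pi\otimes\chi)$ converges absolutely for $\operatorname{Re}s>\frac r2+1$. This is \cite[Theorem A]{Shi}, where the variable is shifted by $r$. Since $\frac m2-r\ge\frac{r+3}2$, the $L$-value is nonzero.

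\emph{The finite places.} The integral $Z_p$ is an invariant functional which is nonzero on $I_p(s_0)$, as one sees from sections supported in the open orbit. Since $m\ge4r+1$, the quotient $I_p(s_0)/R(U_p)$ is zero, with two possible exceptions. For $m=4r+2$ it may be the trivial representation, and for $m=4r+1$ it may be an even Weil representation. These results are due to Kudla and Rallis \cite{KR92} and to Sweet; see \cite[Proposition 5.1 (iv), (d), (e)]{Ku20} or \cite[\S7]{GI}.

In either exceptional case, $I_p(s_0)/R(U_p)$ is a quotient of $S(A^{2r})$, for a quadratic space $A$ of dimension $4r+2-m<r$. If $Z_p$ vanished on $R(U_p)$, then $\pi_p$ would be a quotient of $S(A^r)$. It would then have no nonzero Fourier coefficient of rank $r$ along the Siegel unipotent radical. But a nonzero holomorphic cusp form has such a coefficient. So $Z_p$ is nonzero on $R(U_p)$.

\emph{The real place.} Write $U_\R=U_0\oplus U_1$, where $U_0$ is positive definite of dimension $d-2$, and $U_1$ is zero or a hyperbolic plane. Choose $v_1,\dots,v_r$ spanning an $r$-dimensional isotropic subspace of $U_0\otimes\C$. Let $\Phi_0$ be the Gaussian on $U_0^r$ multiplied by $\det((x_i,v_l))^2$. It is a lowest weight vector of weight $\frac{d-2}2+2=k$, and it generates a copy of $\pi_\infty$ \cite{KV}.

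The Weil representation of a hyperbolic plane is the linear action of $\Sp_{2r}(\R)$ on $L^2(\R^{2r})$. Let $\Phi_1$ be the Gaussian in this model, or $1$ if $U_1=0$. Take $\Phi_\infty=\Phi'_\infty=\Phi_0\otimes\Phi_1$, and take $f_\infty=f'_\infty$ of lowest weight. Then $Z_\infty$ is a positive multiple of
$$\int|\langle\pi_\infty(g)f_\infty,f_\infty\rangle|^2\,\langle\omega(g)\Phi_1,\Phi_1\rangle\,dg>0.$$
Thus the right side of \eqref{RIP} is nonzero for suitable data.
\end{proof}

\subsection{Constant terms}
Let $N_J$ be the unipotent radical of the stabilizer of $J$, and denote the constant term along $N_J$ by a subscript $J$. For $a\in\mathrm{GL}(J)(\A)$ and $u\in\SO(U)(\A)$, Rallis' formula \cite[Theorem I.1.1]{Ral} reads
\begin{equation}\label{CT}
\theta_V(f,\Phi)_J(auh)=|\det a|^r\,\theta_U\big(f,(\omega(h)\Phi)^\flat\big)(u),\qquad
\Phi^\flat(x)=\int_{J(\A)^r}\Phi(x+y)\,dy.
\end{equation}

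\begin{cor}\label{inj}
If $d+2-2j\ge3r+3$, then the map $\alpha\mapsto\alpha_J$ is injective on $\HH_r$.
\end{cor}

\begin{proof}
Otherwise the kernel contains a nonzero space $\xi\,\HH(\pi)$, by Lemma~\ref{span}. The constant term then vanishes on a nonzero vector of $\Theta_V(\pi)$, hence on all of $\Theta_V(\pi)$ by Lemma~\ref{irred}. Since $\Phi\mapsto\Phi^\flat$ is surjective, \eqref{CT} gives $\Theta_U(\pi)=0$. This contradicts Proposition~\ref{lift}.
\end{proof}

\section{Restriction to the boundary}\label{sec4}

We must now show that these constant terms are nonzero in cohomology. Related results have been obtained by Rohlfs and Speh \cite{RS} for residual classes, and by Funke and Millson \cite{FM} for theta forms. In our situation there is a short direct argument.

\subsection{Primitive classes}\label{sec41}
Fix an isotropic plane $J_2\subset V$ and a line $J_1=\Q e\subset J_2$. For a class of level $K$, put $\Gamma=H(\Q)\cap K$ and let $\Gamma_e$ be the stabilizer of $e$. By a \emph{boundary nilmanifold} we mean a quotient
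$$(\Gamma\cap N_{J_2})\back N_{J_2}(\R)\,z,\qquad z\in D.$$
Its map to $S_K$ factors through $\Gamma_e\back D$.

\begin{prop}\label{restrict}
Assume \eqref{range}, and let $\alpha\in\HH_r$ be nonzero.

{\rm (i)} Some $H(\A_f)$-translate of $\alpha$ has nonzero image in $H^{2r}(\Gamma_e\back D)$.

{\rm (ii)} If $d\ge3r+5$, some translate has nonzero image in the cohomology of a boundary nilmanifold.
\end{prop}

\begin{proof}
\emph{Case 1: $\alpha_{J_2}\ne0$.} By Corollary~\ref{inj}, this case always occurs when $d\ge3r+5$. We prove the conclusion of (ii), which implies that of (i).

Write $V=J_2\oplus U\oplus J_2^*$. After translating $\alpha$, we may assume that $\alpha_{J_2}$ is nonzero at a point $(z,1)$. Moving $z$ by $N_{J_2}(\R)$, we may assume that $z$ is orthogonal to $U$. The compact group $\SO(U_\R)$ then fixes $z$. The local theta lift of $\pi_\infty$ to this group has highest weight $(2^r)$ \cite{KV}. By Lemma~\ref{span} and \eqref{CT}, the vector $\alpha_{J_2}(z)$ is isotypic of this type.

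As $\SO(U_\R)$-modules, $T_zD$ and the tangent space $\mathfrak n$ to the orbit of $N_{J_2}(\R)$ are
$$T_zD=U_\R^{\oplus2}\oplus\R^4\ \supset\ \mathfrak n=U_\R^{\oplus2}\oplus\R.$$
The weight $(2^r)$ does not occur in $U_\C^{\otimes i}$ for $i<2r$. Hence $\alpha_{J_2}(z)$ lies in $\wedge^{2r}(U_\C^{\oplus2})^*$, and its restriction to $\mathfrak n$ is nonzero. For the same reason, this restriction is not in the image of $\wedge^{2r-1}\mathfrak n_\C^*$. It therefore defines a nonzero class in $H^{2r}(\mathfrak n)$. By Nomizu's theorem, this is the restriction of $\alpha$ to the nilmanifold.

\emph{Case 2: $\alpha_{J_2}=0$.} Write $V=J_1\oplus U\oplus J_1^*$, so that $U$ has signature $(d-1,1)$. By Corollary~\ref{inj}, we may assume after translation that $\alpha_{J_1}$ is nonzero on $D^+\times\{1\}$, for a component $D^+$ of $D$. Its coefficients are cusp forms on $\SO(U)$, because their constant terms factor through $\alpha_{J_2}$.

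Realize $D^+$ as a tube domain $\{x+iy\mid x\in U_\R,\ y\in\mathcal C\}$. Here $\mathcal C=\R_{>0}\times\mathbb H^{d-1}$ is a cone over hyperbolic space, with radial coordinate $t$. The group $N_{J_1}(\R)$ acts by translations in $x$. Forms invariant under these translations are forms on $\mathcal C$ with values in $\wedge^\bullet U_\C^*$, and their de Rham complex splits according to the degree in $dx$. In particular, each component of $\alpha_{J_1}$ is closed. By \eqref{CT}, the dilation $(x,y)\mapsto(sx,sy)$ multiplies $\alpha_{J_1}$ by $s^r$.

In \eqref{tensor}, take $f_1,e_0$ spanning $(J_1\oplus J_1^*)_\R$ and the other basis vectors in $U_\R$, and transport this frame by the stabilizer of $J_1$. Then $b_0,a_1,\dots,a_{d-1}$ span the differentials $dx$. The form $a_0$ is a multiple of $dt/t$, and $b_1,\dots,b_{d-1}$ form a coframe of $\mathbb H^{d-1}$. Let $W$ be the tensor of $\alpha_{J_1}$ in this frame.

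The component $\gamma$ of degree $r+1$ in $dx$ consists of the terms with $0\in I'$ and $0\notin I$. It is closed and does not involve $dt$, so it is invariant under $y\mapsto sy$. On the other hand, this map multiplies it by $s^{r-(r+1)}$. Hence $\gamma=0$. By symmetry, $W_{I,I'}=0$ whenever $0$ belongs to exactly one of $I$ and $I'$.

The restriction to $\mathbb H^{d-1}$ of the component of degree $r$ in $dx$ is
$$\beta=\sum_{0\notin I\cup I'}W_{I,I'}\,a_I\wedge b_{I'}.$$
Since $W$ is traceless, the coefficients with $0\in I\cap I'$ are linear combinations of those appearing in $\beta$. As $W\ne0$, we conclude that $\beta\ne0$.

Thus $\beta$ is a nonzero cuspidal $r$-form on an arithmetic quotient of $\mathbb H^{d-1}$, with values in the local system $\wedge^rU_\C^*$. By \eqref{CT} and the theta correspondence for infinitesimal characters \cite{Prz}, its coefficients have infinitesimal character
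$$\big(\tfrac d2,\dots,\tfrac d2-r+1,\ \tfrac d2-r-1,\tfrac d2-r-2,\dots\big).$$
This is also the infinitesimal character of $\wedge^rU_\C$. By Kuga's lemma, $\beta$ is harmonic. A nonzero cuspidal harmonic form is not exact \cite[Corollary 5.5]{Bor}. But $\beta$ is obtained from the pullback of $\alpha$ to $\Gamma_e\back D$ by a map of complexes, namely by averaging over $x$, taking a component, and restricting. So that pullback is not exact either.
\end{proof}

\subsection{Multiples of the Hodge class}
The map $\Gamma_e\back D\to S_K$ is homotopic to a map into the Borel--Serre boundary, so it kills interior classes. It also kills $\lambda$, because pairing with $e$ trivializes $\LL$. Multiples of $\lambda$ therefore need a separate argument.

\begin{lem}\label{multiples}
Let $X$ be a component of $S_K$, with $d\ge6$.

{\rm (i)} The class $\lambda$ is not interior on $X$.

{\rm (ii)} If $\delta\in H^2(X)$ and $\lambda\delta$ is interior, then $\delta$ vanishes on every boundary nilmanifold of $X$.
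\end{lem}

\begin{proof}
Let $\widetilde X\to X^*$ be a smooth projective toroidal compactification with simple normal crossings boundary \cite{AMRT}. By the decomposition theorem \cite{BBD}, the intersection complex of $X^*$ is a direct summand of the direct image of the constant sheaf, by a splitting which is the identity over $X$. This gives a $\C[\lambda]$-linear map
$$\sigma:IH^\bullet(X^*)\longrightarrow H^\bullet(\widetilde X),$$
compatible with the maps from $H^\bullet_c(X)$ and to $H^\bullet(X)$. In degrees at most $4$ we have $IH^\bullet(X^*)=H^\bullet(X)$. In these degrees, $\sigma$ therefore sends an interior class to a class vanishing on each boundary divisor.

Consider the divisor $Y$ lying over a one dimensional cusp; such cusps exist since $V$ has Witt index $2$. It is fibered over a complete curve, with general fiber an abelian variety $A$ of dimension $d-2$. The class $\lambda|_Y$ is a positive multiple of $[A]$. Since $\sigma(\lambda)=\lambda\,\sigma(1)=\lambda$, this proves (i).

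For (ii), put $\tilde\delta=\sigma(\delta)$. Then $\lambda\tilde\delta|_Y=0$, so
$$\int_A\tilde\delta\cdot\eta=0\qquad\text{for every }\eta\in H^{2d-6}(\widetilde X).$$
Let $h$ be an ample class on $\widetilde X$. Taking $\eta=h^{d-3}$ shows that $\tilde\delta|_A$ is primitive. Next take $\eta$ to be $h^{d-4}$ times the conjugate of a Hodge component of $\tilde\delta$. The Hodge--Riemann relations show that this component vanishes on $A$. Thus $\tilde\delta|_A=0$. The nilmanifold belonging to the cusp is homotopic in $X$ to the normal circle bundle of $Y$ along $A$. Hence $\delta$ vanishes on it.
\end{proof}

\subsection{Proof of Theorem B}
Pullback under a finite surjective map is injective on rational cohomology and preserves weights. So we may assume that $X$ is a component of some $S_K$.

The space $W_iH^i(X)$ is the image of $IH^i(X^*)\to H^i(X)$ \cite{Dur}, a fact also used in \cite{Pet}. The transpose of this map is $H_c^{2d-i}(X)\to IH^{2d-i}(X^*)$. Therefore, under \eqref{range},
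\begin{equation}\label{duality}
\dim W_{2d-2r}H^{2d-2r}(X)=\dim H^{2r}_!(X).
\end{equation}
We extend classes on $X$ by zero to $S_K$. Note that $H(\A_f)$ preserves both the interior classes and the decomposition \eqref{decomp}.

Suppose that $d\ge6$, and that $\lambda\alpha_0+\alpha_1$ is interior, with $\alpha_i\in\HH_i$. Every translate of $\alpha_1$ then vanishes in $H^2(\Gamma_e\back D)$. So $\alpha_1=0$, by Proposition~\ref{restrict}(i). The locally constant function $\alpha_0$ vanishes by Lemma~\ref{multiples}(i). Thus $H^2_!(X)=0$, and \eqref{duality} gives part (ii).

Suppose that $d\ge9$, and that $\lambda^2\alpha_0+\lambda\alpha_1+\alpha_2$ is interior. In the same way, Proposition~\ref{restrict}(i) with $r=2$ gives $\alpha_2=0$. The class $\lambda^2\alpha_0$ is interior by \eqref{lambda}, and hence so is $\lambda\alpha_1$. By Lemma~\ref{multiples}(ii), every translate of $\alpha_1$ vanishes on every boundary nilmanifold. Proposition~\ref{restrict}(ii) with $r=1$ now gives $\alpha_1=0$. Thus $H^4_!(X)=\C\lambda^2$. By \eqref{duality}, $W_{2d-4}H^{2d-4}(X)$ is a line. It contains $\lambda^{d-2}\ne0$, which proves part (i). \qed

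\section{Local supercuspidal functions}\label{sec5}

It remains to construct the weight functions used in Section~\ref{sec2}.

\subsection{Existence}
We use two facts about the local theta correspondence over $\Q_p$.

(a) The first nonzero lift, in a Witt tower, of an irreducible supercuspidal representation is irreducible and supercuspidal \cite{Ku86}, \cite[Chapter 3]{MVW}.

(b) The conservation relations of Sun and Zhu \cite{SZ} hold. For an irreducible representation $\rho$ of $\Or(A)$, let $n(\rho)$ be the least $n$ for which $\rho$ is a quotient of $S(A^n)$. Then
$$n(\rho)+n(\rho\otimes\det)=\dim A.$$
On the other side, there are two Witt towers of quadratic spaces with a given discriminant character and a given parity of dimension. The dimensions of their anisotropic kernels add up to $4$. The dimensions in which an irreducible representation of $\Mp_{2c}(\Q_p)$, of the appropriate parity, first occurs in these two towers add up to $4c+4$.

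\begin{prop}\label{local}
Let $c\in\{1,2\}$ and $2c+2\le d\le3c+2$. If $V_p$ has dimension $d+2$ and Witt index $2c$, then $S(V_p^c)^{\scu}\ne0$.
\end{prop}

\begin{proof}
Let $A$ be the anisotropic kernel of the tower paired with that of $V_p$. Its dimension is $a=4c+2-d$. Thus $a\in\{1,2\}$ if $c=1$, and $a\in\{2,3,4\}$ if $c=2$. We claim that the compact group $\Or(A)$ has an irreducible representation $\rho$ with $n(\rho)=c$.

If $c=1$, take a nontrivial constituent of $S(A)$. Suppose that $c=2$. For $a=2$, take $\rho=\det$. For $a=3$, choose $\rho'$ nontrivial on $\SO(A)$. The integers $n(\rho')$ and $n(\rho'\otimes\det)$ are positive with sum $3$, so one of them is $2$.

For $a=4$, the space $A$ is the quaternion division algebra $\mathbb B$, and
$$\SO(A)=\{\,(b_1,b_2)\in\mathbb B^\times\times\mathbb B^\times\mid \mathrm{N}(b_1)=\mathrm{N}(b_2)\,\}/\Q_p^\times.$$
Inflate an irreducible representation of $\mathbb B^\times/\Q_p^\times$ of dimension greater than $1$ through the first projection. The result is not invariant under exchange of the two factors. It therefore induces an irreducible representation $\rho$ of $\Or(A)$ with $\rho\simeq\rho\otimes\det$. By (b), $n(\rho)=2$. This proves the claim.

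By (a), the lift $\pi_p$ of $\rho$ to $\Mp_{2c}(\Q_p)$ is supercuspidal. In the tower of $A$ it first occurs in dimension $a$. By (b), it first occurs in the other tower in dimension $4c+4-a=d+2$, that is, for $V_p$. By (a) again, $S(V_p^c)$ has a nonzero supercuspidal quotient. The proposition follows from the exactness of $E\mapsto E^{\scu}$.
\end{proof}

\subsection{The lattice $E_8$}
Finally we prove \eqref{example}. Let $M=E_8\oplus A_2(-2)$ and $p=2$, and let $K_2$ be the stabilizer of $M_2$ in $G(\Q_2)$. It acts on the quadratic space
$$\overline M=M_2/(M_2\cap2M_2^\vee)=E_8/2E_8$$
over $\mathbb F_2$. The orthogonal group of $\overline M$ is $W(E_8)/\{\pm1\}$, and its nonsingular vectors correspond to the pairs of opposite roots.

Two nonsingular vectors with inner product $1$ lift to roots $u_1,u_2$ with $(u_1,u_2)=-1$, uniquely up to a common sign. Let $l$ be a linear form on $\wedge^2(E_8\otimes\C)$. If $y\in M_2^2$ reduces to such a pair, put
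$$\varphi_l(y)=l(u_1\wedge u_2),$$
and put $\varphi_l(y)=0$ for all other $y\in V_2^2$.

The simple group $\Omega_8^+(2)$ has a unique nontrivial irreducible representation of degree at most $28$ \cite{Atlas}. Its cuspidal unipotent representation has degree $\frac12q^3(q-1)^4(q^2+q+1)$ with $q=2$, which is $28$ \cite{Lus}. So $\wedge^2(E_8\otimes\C)$ is irreducible and cuspidal for $\Omega_8^+(2)$, and the functions $\varphi_l$ form a copy of it.

\begin{lem}
The functions $\varphi_l$ lie in $S(V_2^2)^{\scu}$, and they form an irreducible $K_2$-module.
\end{lem}

\begin{proof}
Let $(u,w)\in M_2$ be a primitive vector whose $E_8$-component $u$ is divisible by $2$. Then $Q(u)\in4\Z_2$, while $Q(w)$ has valuation $1$. So $(u,w)$ is not isotropic.

Hence, for a nonzero isotropic subspace $J\subset V_2$, the lattice $J\cap M_2$ maps onto a totally singular subspace $\overline J\subset\overline M$ of the same dimension. It is then a maximal isotropic sublattice of a unimodular hyperbolic summand of $M_2$. Lifting Eichler transformations, we see that $N_J(\Q_2)\cap K_2$ maps onto the unipotent radical of the stabilizer of $\overline J$. By cuspidality, the average of $\varphi_l$ over this group is zero. As $J$ is arbitrary, all proper Jacquet modules of the representation generated by $\varphi_l$ vanish.

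These unipotent radicals generate $\Omega_8^+(2)$, so the image of $K_2$ contains this group. Irreducibility follows.
\end{proof}

Apply Proposition~\ref{nonzero} with $q=3$, and with $x$ a pair of roots of $E_8$ of inner product $-1$. The $K_2$-equivariant map
$$l\longmapsto Z(T,\varphi_l\otimes\varphi^p)\ \in H^4(X)^{\scu}$$
is nonzero, hence injective. The weights are supported on $M^2$ and depend only on the class modulo $6M$. So these cycles are defined on $\FF_{\Lambda_6}$. By Proposition~\ref{HL}, their products with $\lambda^4$ span a subspace of dimension $28$ of $RH^6(\FF_{\Lambda_6})\otimes\C$. The nonzero class $\lambda^6$ is invariant under $G(\Q_2)$, so it does not lie in the supercuspidal part. This proves \eqref{example}.

\end{document}
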